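\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\bZ}{\mathbb Z}
\newcommand{\bP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\ul}{\underline}
\newcommand{\wS}{\widehat S}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Stable constant Jordan types]{The stable Jordan types of modules of
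constant Jordan type for $\bZ/p\times\bZ/p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the stable Jordan types of modules of constant Jordan type for
$\bZ/p\times\bZ/p$, provided that every block size which occurs does so at
least $N$ times, where $N$ depends only on $p$. The conditions proposed by
Suslin and by Rickard are necessary, but they are not sufficient. There is a
further family of congruences modulo $p^2$, indexed by the intervals of block
sizes which satisfy a two-sided ballot condition. For large multiplicities the
three conditions together are sufficient.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In \cite{CFP}, Carlson, Friedlander and Pevtsova singled out the modules of
constant Jordan type for a finite group scheme. For the group
$E=\bZ/p\times\bZ/p$, such a module is a pair of commuting matrices $x,y$ with
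$x^p=y^p=0$ for which the combinations $\alpha x+\beta y$,
$(\alpha,\beta)\ne(0,0)$, are all conjugate. The first problem posed at the end
of that paper is to say which Jordan types occur \cite[9.1]{CFP}. Its authors
recommend the stable form of the problem, in which blocks of size $p$ are
disregarded, and they stress that it is open already for $E$. The purpose of
this paper is to solve the stable problem for $E$, under the restriction that
each block size which occurs should occur sufficiently often.

The difficulty lies with types from which some block sizes are missing.
Carlson, Friedlander and Suslin \cite{CFS} constructed large families of
modules in which all sizes up to the largest occur, and Carlson and Friedlander
\cite{CF} studied the types of virtual modules. In the other direction, Suslin
asked whether a block of size $i$, $1<i<p$, is always accompanied by one of
size $i-1$ or $i+1$ \cite[9.6]{CFP}. Rickard conjectured that if the size $i$
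is missing, then the number of larger blocks is divisible by $p$. Benson
excluded a single non-projective block of size between $2$ and $p-2$
\cite{B1} and proved the case $i=1$ of Rickard's conjecture \cite{B2}. Baland
\cite{Ba} obtained restrictions on types with two non-projective blocks. An
account of this work is given in \cite{B3}.

Our main result is Theorem \ref{main}. It lists three conditions, which are
necessary for every stable type and sufficient when the multiplicities are
large. Two of them are the stable forms of the statements of Suslin and
Rickard. The third appears not to have been anticipated. Call an interval of
block sizes \emph{sparse} if, reading it from either end, one has at every
stage met at least as many missing sizes as occurring ones. Then the number of
blocks with size in a sparse interval is divisible by $p^2$
(Theorem \ref{square}). For example, if $p=7$, then $2[2]+5[3]$ is a constant
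Jordan type, whereas $a[3]+b[4]$ cannot be a stable constant Jordan type unless
$49$ divides $a+b$.

The first half of the paper proves necessity. We write $y$ as a matrix of
polynomials in $t=x+\lambda y$ and keep only the rows and columns belonging to
blocks in a given interval. This submatrix depends on choices. In
\S\ref{bases} we observe that its trace is well defined modulo $t^2$, which
gives Rickard's condition by an argument in the spirit of Gabber's \cite{G}.
Suslin's condition is obtained similarly. In \S\ref{cong} we use a differential
equation satisfied by the submatrix to show that, for a sparse interval, the
first $p$ coefficients of its characteristic polynomial are well defined to the
precision needed for the congruence modulo $p^2$.

The second half proves sufficiency. Proposition \ref{realize} produces
$kE$-modules from vector bundles on $\bP^1$ with a connection and two
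horizontal operators. It extends the rank two case of the realization theorem
of Benson and Pevtsova \cite{BP}, and it is an explicit instance of an
equivalence of Orlov \cite{O}. In \S\ref{constr} and \S\ref{loops} we construct
such bundles from matrices. Theorem \ref{lattice} then identifies the group
generated by the stable types with a given set of block sizes, and the main
theorem follows.

Some hypothesis on the multiplicities is needed (Example \ref{one}). We do not
decide all types with a small positive multiplicity, and for groups of higher
rank we prove only necessity. These problems are recorded in \S\ref{qc}.

Throughout, $k$ is an algebraically closed field of characteristic $p$, and
$kE=k[x,y]/(x^p,y^p)$. All $kE$-modules are finite dimensional. We assume
$p\ge5$, since for $p\le 3$ every stable type is that of a direct sum of copies
of $k$ and $\Omega k$.

\section{Three conditions on a Jordan type}
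\label{statement}

In this section we state the main theorem and illustrate it. We write $[i]$ for
a Jordan block of size $i$. By \cite[1.7, 1.10]{CFP}, a $kE$-module has
constant Jordan type $\sum_{i=1}^pa_i[i]$ if and only if $\alpha x+\beta y$ has
this type for every $(\alpha:\beta)\in\bP^1(k)$. Its stable type is then
$\sum_{i<p}a_i[i]$, and we call a stable type \emph{realizable} if it arises in
this way. In stable types we put $[0]=[p]=0$. Realizable types are closed under
addition and, by means of the Heller shift, under the reflection
$[i]\mapsto[p-i]$.

\begin{defn}
Let $S\subset\{1,\dots,p-1\}$ and put $\wS=S\cup\{0,p\}$. A \emph{gap} is an
element of $\{1,\dots,p-1\}$ which is not in $S$. An interval of integers
$J\subset\{1,\dots,p-1\}$ is \emph{sparse} if every initial subinterval and
every terminal subinterval of $J$ contains at least as many gaps as elements
of $S$.
\end{defn}

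\begin{thm}
\label{main}
Let $\ul a=\sum_{i\in S}a_i[i]$ with $a_i>0$ for all $i\in S$, and consider the
following conditions.
\begin{enumerate}
\item[(A)] If $i\in S$, then $i-1\in\wS$ or $i+1\in\wS$.
\item[(B)] If $i<j$ are gaps, then $p$ divides $\sum_{i<\ell<j}a_\ell$.
\item[(C)] If $J$ is sparse, then $p^2$ divides $\sum_{\ell\in J}a_\ell$.
\end{enumerate}
If $\ul a$ is realizable, then {\rm(A)}, {\rm(B)} and {\rm(C)} hold.
Conversely, there is an integer $N$, depending only on $p$, such that $\ul a$
is realizable whenever {\rm(A)}, {\rm(B)} and {\rm(C)} hold and $a_i\ge N$ for
all $i\in S$.
\end{thm}

\begin{ex}
Let $S=\{u,u+1,\dots,v\}$ with $2\le u<v\le p-2$. A sparse interval meeting $S$
must contain $S$, and there is one exactly when
\[
v-u+1\le\min(u-1,\ p-1-v).
\]
In that case the condition on $\ul a$ is that $p^2$ divide the number of
blocks. Otherwise it is that $p$ divide this number. The type $(p-2)[3]+2[2]$
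of \cite[2.4]{CFP} falls under the second case.
\end{ex}

\begin{ex}
Let $p\ge13$. For $S=\{3,4,6,7\}$ no sparse interval meets $S$, and the
conditions are $p\mid a_3+a_4$ and $p\mid a_6+a_7$. For $S=\{4,5,7,8\}$ the
interval $\{1,\dots,11\}$ is sparse, and the conditions are $p\mid a_4+a_5$ and
$p^2\mid a_4+a_5+a_7+a_8$.
\end{ex}

\begin{remark}
By restriction, (A), (B) and (C) hold for modules of constant Jordan type over
any finite group scheme containing $E$, and so over any finite group of
$p$-rank at least two.
\end{remark}

We shall use the following notation for the two charts of $\bP^1$:
\[
\cO_0=k[\lambda],\qquad \cO_\infty=k[\lambda^{-1}],\qquad
\cO=k[\lambda^{\pm1}],
\]
\[
t=x+\lambda y,\qquad t'=\lambda^{-1}t=y+\lambda^{-1}x .
\]
The substitution $x\leftrightarrow y$, $\lambda\leftrightarrow\lambda^{-1}$
interchanges the charts. The letter $t$ also denotes an indeterminate which
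acts by the operator $t$, and $\nu$ denotes the $t$-adic valuation.

\section{Jordan bases and the conditions of Suslin and Rickard}
\label{bases}

In this section and the next, $M$ is a $kE$-module of constant Jordan type
$\sum_{i=1}^pa_i[i]$, and $S=\{i<p: a_i\ne0\}$. We describe the action of $y$
in terms of the Jordan blocks of $t$, and we deduce (A) and (B).

Every power of $t$ has constant rank on $M\otimes\cO_0$. Hence $\Ker t^i$ and
$\Ker t^{i-1}+t\Ker t^{i+1}$ are direct summands whose formation commutes with
specialization of $\lambda$. Choose, for each $i$, a basis of a complement of
the second in the first. We obtain a \emph{Jordan basis}, that is, elements
$e_b$ such that
\[
M\otimes\cO_0=\bigoplus_b\cO_0[t]e_b,\qquad
\cO_0[t]e_b\cong\cO_0[t]/(t^{\ell_b}).
\]
The operator $\nabla=1\otimes\partial_\lambda$ commutes with $y$, and
$[\nabla,t]=y$. Choose matrices $Y$ and $A$ over $\cO_0[t]$ with
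$ye_b=\sum_cY_{cb}e_c$ and $\nabla e_b=\sum_cA_{cb}e_c$. Put
\begin{equation}
\label{primes}
D=\operatorname{diag}(t^{\ell_b}),\qquad Y'=D^{-1}YD,\qquad
A'=D^{-1}(AD+Y\partial_tD).
\end{equation}

\begin{lemma}
\label{local}
\begin{enumerate}
\item $Y'$ and $A'$ have entries in $\cO_0[t]$. In particular,
$\nu(Y_{cb})\ge\ell_c-\ell_b$.
\item $\nu(A_{cb})\ge\ell_c-\ell_b-1$ and $\nu(A'_{cb})\ge\ell_b-\ell_c-1$.
\item If $\ell_b=\ell_c<p$, then $t$ divides $Y_{cb}=Y'_{cb}$.
\item Row $c$ of $\partial_\lambda Y+Y\partial_tY+[A,Y]$ is divisible by
$t^{\ell_c}$.
\end{enumerate}
\end{lemma}

\begin{proof}
If an element of $M\otimes\cO_0$ is represented by a column $g$ over
$\cO_0[t]$, then its images under $y$ and $\nabla$ are represented by $Yg$ and
$\partial_\lambda g+Y\partial_tg+Ag$. The columns of $D$ represent zero, which
gives (1). Parts (2) and (3) follow from (1) and the formula
\begin{equation}
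\label{entry}
t^{\ell_c}A'_{cb}=t^{\ell_b}A_{cb}+\ell_bt^{\ell_b-1}Y_{cb}.
\end{equation}
Part (4) expresses the equation $\nabla ye_b=y\nabla e_b$.
\end{proof}

Fix an interval $J=\{m+1,\dots,m'-1\}$ with $m\ge0$, and let
$I=\{b:\ell_b\in J\}$. A subscript $I$ denotes the $I\times I$ submatrix. For
$b\in I$ put
\[
u_b=\ell_b-m,\qquad u'_b=m'-\ell_b,
\]
and let $U=t^{-m}D_I$ and $U'=t^{m'}D_I^{-1}$ be the diagonal matrices with
entries $t^{u_b}$ and $t^{u'_b}$.

The matrix $X_0=t-\lambda Y_I$ is the $I\times I$ submatrix of a matrix of $x$.
Choose also a Jordan basis of $M\otimes\cO_\infty$ for $t'$, indexed in the
same way, and let $X_\infty$ be the corresponding submatrix of a matrix of $x$.
It has entries in $\cO_\infty[t']$. Modulo $t'$ it is a diagonal block of a
block triangular nilpotent matrix, and hence is nilpotent.

\begin{lemma}
\label{compare}
Over $\cO[[t]]$, the matrix $X_\infty$ is conjugate to $X_0+H$, where
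$H=UB+B'U'$ for some matrices $B,B'$ over $\cO[[t]]$.
\end{lemma}

\begin{proof}
Let $\Mat$ be the ring of $I\times I$ matrices over $\cO[[t]]$, and put
\[
\cA=\Mat\cap D_I\Mat D_I^{-1},\qquad \cH=U\Mat+\Mat U'.
\]
Then $\cH$ is a two-sided ideal of $\cA$ contained in $t\cA$. If $G$ is a
matrix of an $\cO[t]$-linear endomorphism of $M\otimes\cO$, then $G_{cb}$ is
well defined modulo $t^{\ell_c}$, and $\nu(G_{cb})\ge\ell_c-\ell_b$. For two
such matrices and $b,c\in I$, a product $G_{cd}\widetilde G_{db}$ therefore has
valuation at least $u_c$ if $\ell_d\le m$, and at least $u'_b$ if
$\ell_d\ge m'$. So $G\mapsto G_I$ defines a ring homomorphism from the
endomorphism ring to $\cA/\cH$. The two Jordan bases differ by an automorphism
of $M\otimes\cO$, and its image in $\cA/\cH$ lifts to a unit of $\cA$.
\end{proof}

We compare the charts by the following observation. If $f\in\cO_\infty[t']$,
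then the coefficient of $t^j$ in $f$ lies in $\lambda^{-j}\cO_\infty$, and
\begin{equation}
\label{nosections}
\cO_0\cap\lambda^{-j}\cO_\infty=0\qquad\text{for }j\ge1.
\end{equation}

\begin{prop}
\label{AB}
\begin{enumerate}
\item If $i$ is a gap, then $p$ divides $\sum_{i<\ell\le p}a_\ell$.
\item If $J$ begins and ends with gaps and $I\ne\emptyset$, then neither $Y_I$
nor $Y'_I$ is divisible by $t$.
\end{enumerate}
Consequently, {\rm(A)} and {\rm(B)} hold.
\end{prop}

\begin{proof}
For (1), take $J=\{i,\dots,p+1\}$. In both parts all $u_b$ and $u'_b$ are at
least $2$, so that $H$ and $D_I^{-1}HD_I$ are divisible by $t^2$.

In (1), the coefficients of $t$ in $\tr X_0$ and $\tr X_\infty$ therefore
agree, and they vanish by \eqref{nosections}. Setting $\lambda=0$ in the first
gives $|I|=0$ in $k$.

In (2), suppose that $t$ divides $Y_I$ or $Y'_I$. Then the coefficients of
$t^{|I|}$ in $\det X_0$ and in $\det X_\infty=\det(X_0+H)$ agree. The first has
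the value $1$ at $\lambda=0$, contradicting \eqref{nosections}.

Condition (B) follows from (1) by subtraction. If $i\in S$ and $i\pm1$ were
both gaps, then (2) for $J=\{i-1,i,i+1\}$ would contradict
Lemma \ref{local}(3). This proves (A).
\end{proof}

The hypothesis $a_i\ge N$ cannot be removed from Theorem \ref{main}, as the
next example shows.

\begin{ex}
\label{one}
The type $[2]+(np-1)[3]$ satisfies (A), (B) and (C), but it is not realizable
for any $n\ge1$. Suppose it were the stable type of $M$. Let $d$ be the index
of the block of size $2$, and let $\ell_b=\ell_c=3$. Reducing the $(c,b)$ entry
in Lemma \ref{local}(4) modulo $t$, and using parts (1)--(3), we find
$A_{cd}Y_{db}\equiv0$. By \eqref{entry}, $A_{cd}\equiv-2Y'_{cd}$. Since $\cO_0$
is a domain, $t$ divides all the $Y_{db}$ or all the $Y'_{cd}$. This
contradicts Proposition \ref{AB}(2) for $J=\{1,2,3,4\}$.
\end{ex}

\section{A congruence modulo $p^2$}
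\label{cong}

We now assume that $J$ is sparse and $I\ne\emptyset$. We drop the subscript
$I$, so that all matrices in this section are $I\times I$ submatrices. The
formulas \eqref{primes} remain valid for them. The first step is to estimate
the error with which they satisfy the differential equation of
Lemma \ref{local}(4).

\begin{lemma}
\label{error}
Let $R=\partial_\lambda Y+Y\partial_tY+[A,Y]$. Then $R=R^-+R^+$ with
\[
\nu(R^-_{cb})\ge u_c-1,\qquad \nu(R^+_{cb})\ge u'_b-1.
\]
The same holds for $R'=\partial_\lambda Y'+Y'\partial_tY'+[A',Y']$, with $u$
and $u'$ interchanged.
\end{lemma}

\begin{proof}
By Lemma \ref{local}(4), $-R_{cb}$ is congruent modulo $t^{\ell_c}$ to the sum
over $d\notin I$ of the terms
$Y_{cd}\partial_tY_{db}+A_{cd}Y_{db}-Y_{cd}A_{db}$ formed from the full
matrices. By Lemma \ref{local}(1) and (2), such a term has valuation at least
$u_c-1$ if $\ell_d\le m$, and at least $u'_b-1$ if $\ell_d\ge m'$.

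Put $\Lambda=D^{-1}\partial_tD$. Then
$\partial_tY'=D^{-1}(\partial_tY)D+[Y',\Lambda]$ and $A'=D^{-1}AD+Y'\Lambda$,
so $R'=D^{-1}RD$. The $(c,b)$ entries of $D^{-1}R^+D$ and $D^{-1}R^-D$ have
valuations at least $u'_c-1$ and $u_b-1$ respectively.
\end{proof}

Let $s=|S\cap J|$. For $b\in I$, let $s_b$ and $s'_b$ be the numbers of
elements of $S\cap J$ which are $\le\ell_b$ and $\ge\ell_b$ respectively, so
that $s_b+s'_b=s+1$. Then $u_b-s_b$ and $u'_b-s'_b$ count the gaps in $J$ below
and above $\ell_b$. Put
\[
w_b=\min(s,\ u_b-s_b),\qquad w'_b=\min(s,\ u'_b-s'_b).
\]
Sparseness of $J$ and Lemma \ref{local}(2) give
\begin{equation}
\label{w}
1\le s_b\le w_b\le u_b-1,\qquad \nu(A_{cb})\ge w_c-w_b,
\end{equation}
and the same inequalities with primes.

\begin{prop}
\label{powers}
For $0\le n\le p-1$ and $b,c\in I$,
\[
\nu\big((Y^n)_{cb}\big)\ge n+1-w_b,\qquad
\nu\big((Y'^{\,n})_{cb}\big)\ge n+1-w'_b .
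\]
\end{prop}

\begin{proof}
Both inequalities hold for $n=0$. Assume them for all exponents up to some
$n\le p-2$. Lemma \ref{error} and \eqref{w} are symmetric in the primed and
unprimed data, so it suffices to prove the first inequality for $n+1$.

The Leibniz rule gives
$\partial_\lambda(Y^n)+Y\partial_t(Y^n)+[A,Y^n]=\sum_{i+j=n-1}Y^iRY^j$, and
hence
\begin{equation}
\label{recursion}
\partial_t(Y^{n+1})=(\partial_tY-A)Y^n-\partial_\lambda(Y^n)+Y^nA
+\sum_{i+j=n-1}Y^iRY^j .
\end{equation}
We claim that column $b$ of each term on the right has valuation at least
$n+1-w_b$. This is clear for the first two terms, and for $Y^nA$ it follows
from \eqref{w}. A product $(Y^i)_{cd}R^-_{df}(Y^j)_{fb}$ has valuation at least
\[
(i+1-w_d)+(u_d-1)+(j+1-w_b)\ \ge\ n+1-w_b .
\]
For $R^+$ we use $(Y^j)_{fb}=t^{\ell_f-\ell_b}(Y'^{\,j})_{fb}$. A product
$(Y^i)_{cd}R^+_{df}(Y^j)_{fb}$ has valuation at least
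\begin{align*}
(i+1-s)+(u'_f-1)+(\ell_f-\ell_b+j+1-w'_b)&=n-s+u'_b-w'_b\\
&\ge n-s+s'_b=n+1-s_b,
\end{align*}
and $s_b\le w_b$. This proves the claim.

It follows that the coefficient of $t^j$ in $(Y^{n+1})_{cb}$ vanishes for
$1\le j\le n+1-w_b$, since these $j$ are less than $p$. It remains to consider
the constant term. By Lemma \ref{local}, $Y_{cb}$ is divisible by $t$ unless
$\ell_c<\ell_b$, and likewise $Y'_{cb}$ unless $\ell_c>\ell_b$. So
$(Y^{n+1})_{cb}$ can have a non-zero constant term only if $n+1\le s_b-1$. In
that case the asserted bound $n+2-w_b$ is not positive.
\end{proof}

\begin{thm}
\label{square}
If $M$ has constant Jordan type and $J$ is sparse, then $p^2$ divides
$\sum_{\ell\in J}a_\ell$.
\end{thm}

\begin{proof}
We work in the ring $\cO[[t]][T]/(T^{p+1})$ and give the monomial $t^jT^n$ the
weight $j-n$. An element has weight at least $w$ if all its monomials do. Let
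$\cW$ be the multiplicative group of elements $1+f$, where $f$ is divisible by
$T$ and has weight at least $1$. Put
\[
d_0=\det(1+TX_0),\qquad d_\infty=\det(1+TX_\infty).
\]
We first show that $d_\infty/d_0\in\cW$.

The estimates of Proposition \ref{powers} hold also for the powers of
$X_0=t-\lambda Y$ and of $D^{-1}X_0D=t-\lambda Y'$, by the binomial theorem.
Let
\[
\Phi=T(1+TX_0)^{-1}=\sum_{n=0}^{p-1}(-1)^nT^{n+1}X_0^n .
\]
Then column $b$ of $\Phi$ has weight at least $-w_b$, and column $b$ of
$\Phi'=D^{-1}\Phi D$ has weight at least $-w'_b$. By Lemma \ref{compare} and
the identity $\det(1+FG)=\det(1+GF)$,
\[
d_\infty/d_0=\det\big(1+\Phi(UB+B'U')\big)
=\det\left(1+\begin{pmatrix}B\Phi U&B\Phi B'\\ U'\Phi U&U'\Phi B'\end{pmatrix}
\right).
\]
The diagonal blocks $B\Phi U$ and $U'\Phi B'=\Phi'U'B'$ have weight at least
$1$, by \eqref{w}. The block $B\Phi B'$ has weight at least $-s$. The block
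$U'\Phi U=t^{m'-m}\Phi'$ has weight at least $s+1$, because
$m'-m-1=|J|\ge2s$. Every term in the expansion of the determinant takes equally
many factors from the two off-diagonal blocks. Hence $d_\infty/d_0\in\cW$.

Suppose that $d_\infty\notin\cW$. Choose a non-zero term $\gamma t^jT^n$ of
$d_\infty$, with $\gamma\in\cO$, $j\le n$, and $n\ge1$ minimal. We have $j\ge1$
because $X_\infty$ is nilpotent modulo $t'$. By the minimality of $n$ and the
previous paragraph, $\gamma$ is also the coefficient of $t^jT^n$ in $d_0$. This
contradicts \eqref{nosections}.

Thus $d_\infty$ and $d_0$ lie in $\cW$. At $\lambda=0$ we have
$d_0=(1+tT)^{|I|}$, all of whose monomials have weight zero. So
$\binom{|I|}{n}$ is divisible by $p$ for $1\le n\le p$. The cases $n=1$ and
$n=p$ show that $p^2$ divides $|I|$.
\end{proof}

This completes the proof of necessity in Theorem \ref{main}.

\section{Modules from bundles with connection}
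\label{bundles}

To construct modules, we replace $M\otimes\cO_{\bP^1}$ by a bundle which need
not be trivial but still carries a connection. Such bundles can be built one
chart at a time.

\begin{defn}
A \emph{system} is a free $\cO$-module $\cM$ of finite rank with commuting
endomorphisms $x,y$ and a connection $\nabla=\nabla_{\partial/\partial\lambda}$
commuting with them, such that $\nabla^p=0$, $t^p=0$, and $t$ has the same
Jordan type at all points $\lambda\ne0$. We write $\tau(\cM)$ for the
associated stable type.

The system is \emph{regular at $0$} if it contains an $\cO_0$-lattice, stable
under $x$, $y$ and $\nabla$, on which $t$ has this Jordan type also at
$\lambda=0$. It is \emph{regular at $\infty$} if the same holds with
$\cO_\infty$, $\lambda^2\nabla$ and $t'$ in place of $\cO_0$, $\nabla$ and $t$.
\end{defn}

\begin{prop}
\label{realize}
If a system $\cM$ is regular at $0$ and at $\infty$, then $\tau(\cM)$ is
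realizable.
\end{prop}

\begin{proof}
The two lattices define a vector bundle on $\bP^1$ with a connection of
$p$-curvature zero. By Cartier descent \cite[5.1]{K}, such a bundle and its
horizontal endomorphisms descend along the Frobenius map
$(\alpha:\beta)\mapsto(\alpha^p:\beta^p)$. We obtain a vector bundle $\cN$ on a
projective line with coordinates $(\xi:\eta)$. It has an action of $Q=k[x,y]$
such that $\xi x^p+\eta y^p=0$, and $\theta=\alpha x+\beta y$ has stable type
$\tau(\cM)$ on the fiber $\cN_z$ at $z=(\alpha^p:\beta^p)$.

Thus $\cN$ is a coherent sheaf on the hypersurface $V\subset\bP^1_Q$ with
equation $\xi x^p+\eta y^p=0$. This hypersurface is integral, and it dominates
both $\bP^1$ and $\operatorname{Spec}Q$. The sheaf $\cO_V(-1)$ has a non-zero
section $\psi$ with $\eta\psi=x^p$ and $\xi\psi=-y^p$.

After twisting $\cN$ sufficiently, we may choose an exact sequence
\[
0\to\cG\to\cO_V(n)^{\oplus r}\to\cN\to0
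\]
with $H^1(\cG(-1))=0$. All three sheaves are flat over $\bP^1$. Put
$K_i=H^0(\cG(i))$, a finitely generated torsion-free $Q$-module, and define
\[
M=K_{-1}/\psi K_0 .
\]
This module is annihilated by $x^p=\psi\eta$ and $y^p=-\psi\xi$, so it is a
finite dimensional $kE$-module.

Since $H^1(\cG(-1))=0$, the resolution of the diagonal of $\bP^1$ gives an
exact sequence on $\bP^1_Q$,
\[
0\to K_{-1}\otimes_Q\cO_{\bP^1_Q}(-1)\to K_0\otimes_Q\cO_{\bP^1_Q}\to\cG\to0 .
\]
Its fiber over $z$ is an exact sequence $0\to K_{-1}\to K_0\to\cG_z\to0$, in
which the first map is multiplication by $\alpha^p\eta-\beta^p\xi$. The
composite of this map with $\psi$ is $\theta^p$. We therefore have an exact
sequence
\[
0\to M\to K_0/\theta^pK_0\to(Q/\theta^pQ)^{\oplus r}\to\cN_z\to0 .
\]
The two middle terms are free over $k[\theta]/(\theta^p)$, because $\theta$
acts injectively on $K_0$ and on $Q$. Over this algebra, $M$ is thus stably
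isomorphic to $\Omega^2\cN_z$, and so to $\cN_z$. Hence every $\theta$ has
stable type $\tau(\cM)$ on $M$. The number of blocks of size $p$ is then
determined by $\dim M$.
\end{proof}

\begin{lemma}
\label{extension}
Let $0\to\cM'\to\cM\to\cM''\to0$ be an exact sequence of systems which splits
over $\cO[t]$. If $\cM'$ and $\cM''$ are regular at $0$, then so is $\cM$. The
same holds at $\infty$.
\end{lemma}

\begin{proof}
Write $\cM=\cM'\oplus\cM''$ over $\cO[t]$. The off-diagonal components of $x$,
$y$ and $\nabla$ are $\cO$-linear maps $\cM''\to\cM'$. If $\cM'_0$ and
$\cM''_0$ are the given lattices, then $\lambda^{-pn}\cM'_0\oplus\cM''_0$ is a
lattice of the required kind for large $n$. The case of $\infty$ is symmetric.
\end{proof}

\section{Constructing systems from matrices}
\label{constr}

From now on we fix a set $S$ satisfying (A). Let $L_S\subset\bZ^S$ be the group
generated by the realizable types all of whose block sizes lie in $S$. In this
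section we describe a class of systems in which the entries of $y$ can be
chosen independently of one another, and we find some first elements of $L_S$.

For integers $\sigma,\rho$ we write $\sigma\succ\rho$ if either $\sigma>\rho$
or $\sigma=\rho\in p\bZ$. A \emph{cell} is a pair of integers
$v=(\sigma,\sigma')$ whose \emph{size} $\sigma'-\sigma$ lies in $\wS$. The
relations $\succ$ and $\ge$ between cells are understood componentwise, and
$v+n$ means $(\sigma+n,\sigma'+n)$. Note that
\begin{equation}
\label{trans}
v_1\ge v_2\succ v_3\ge v_4\quad\text{implies}\quad v_1\succ v_4 .
\end{equation}

\begin{defn}
Let $v_b=(\sigma_b,\sigma'_b)$ be a finite family of cells. Let $Y$ be a matrix
over $k[\lambda^{\pm p},t^{\pm p}]$ such that
\begin{equation}
\label{allowed}
v_b+n\succ v_c\quad\text{whenever $t^n$ occurs in $Y_{cb}$.}
\end{equation}
On the free module $\bigoplus_b\cO[t^{\pm1}]f_b$ put $y=Y$, $x=t-\lambda Y$ and
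$\nabla=\partial_\lambda+Y\partial_t$. The associated \emph{matrix system} is
$P/P'$, where
\[
P=\bigoplus_bt^{\sigma_b}\cO[t]f_b,\qquad
P'=\bigoplus_bt^{\sigma'_b}\cO[t]f_b .
\]
\end{defn}

This is indeed a system. The operators $Y$, $\partial_\lambda$ and $\partial_t$
commute, so $\nabla^p=0$ and $\nabla$ commutes with $x$ and $y$. Since
$\nabla(t^if_b)=it^{i-1}Yf_b$, condition \eqref{allowed} makes $P$ and $P'$
stable under $y$ and $\nabla$. The sizes of the Jordan blocks of $t$ are the
sizes of the cells.

The following changes of basis preserve $P$, $P'$ and the formula for $\nabla$.
By \eqref{trans} they also preserve \eqref{allowed}.
\begin{enumerate}
\item[(i)] Replace $f_b$ by $\lambda^it^nf_b$ and $v_b$ by $v_b-n$, where
$i,n\in p\bZ$.
\item[(ii)] Replace $f_b$ by $f_b\pm f_c$, where $c\ne b$ and $v_b\ge v_c$.
\end{enumerate}

The \emph{graph} of a matrix system has an arrow $b\to c$ whenever
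$Y_{cb}\ne0$. If $Y$ is block triangular, then the system is an iterated
extension, split over $\cO[t]$, of the systems given by the diagonal blocks, so
Lemma \ref{extension} applies. A system with one cell and $Y=0$ is regular
at $0$. Consequently, \emph{a matrix system whose graph has no oriented cycle
is regular at $0$}.

Put $\eps=\lambda^{-p}$. A \emph{string} is a sequence of cells
$v_0\succ v_1\succ\dots\succ v_{n-1}$ such that $p\mid n$ and
$v_l\le v_{l+1}+1$ for all $l$. It defines two matrix systems. In $\cT^0$ we
put $Yf_l=f_{l+1}$, where $f_n=0$. In $\cT^\eps$ we add the term
$\eps t^pf_{pj}$ to $Yf_{pj+p-1}$, for every $j$.

\begin{lemma}
\label{string}
The system $\cT^\eps$ is regular at $\infty$. If $p^2\mid n$ and
\begin{equation}
\label{closing}
\sigma_{n-1}+p^2-1\ \ge\ \sigma'_{n-p^2},
\end{equation}
then $\cT^\eps\cong\cT^0$, and this system is regular at $0$ and at $\infty$.
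\end{lemma}

\begin{proof}
Since $y^p-\eps t^p=-\eps x^p$, the free module used to define $\cT^\eps$ can
be identified with the ring
\[
\cO[t^{\pm1},y]/(y^p-\eps t^p)^{n/p}=\cO[t^{\pm1},x]/(x^n)
\]
by setting $f_{pj+i}=y^i(y^p-\eps t^p)^j$ for $0\le i<p$. Then $\nabla$ is the
derivation which extends $\partial_\lambda$ and kills $x$ and $y$. Each of
$f_l$, $y^l$ and $x^l$ is a form of degree $l$ in $t$ and $y$ in which the
coefficient of $y^l$ is a unit of $\cO$. Because $v_{l-j}\le v_l+j$, these
three bases define the same $P$ and the same $P'$.

In the basis $x^l$, the system $\cT^\eps$ is obtained from $\cT^0$ by
interchanging the two charts. As $\cT^0$ is regular at $0$, it follows that
$\cT^\eps$ is regular at $\infty$.

Now let $p^2\mid n$. In the basis $y^l$, the matrix of $\cT^\eps$ differs from
that of $\cT^0$ only in the last column, which is a combination of the elements
$t^{p^2j}y^{n-p^2j}$ with $j\ge1$. These terms contribute nothing to $y$ or
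$\nabla$ on $P/P'$ if $\sigma_{n-1}-1+p^2j\ge\sigma'_{n-p^2j}$. This inequality
follows from \eqref{closing}, since
$\sigma'_{n-p^2j}\le\sigma'_{n-p^2}+p^2(j-1)$.
\end{proof}

\begin{prop}
\label{rays}
Let $\ell\in S$. There is a type $\tau_\ell\in\bZ^S$ with the following
property. For every $j\ge0$ there is a string of stable type
$\tau_\ell+jp^2[\ell]$, with $\cT^\eps\cong\cT^0$, which begins with cells
$v,v-1,\dots,v-jp^2$ of size $\ell$.

In particular, these types are realizable and $p^2[\ell]\in L_S$. If also
$\ell+1\in S$, then $[\ell]-[\ell+1]\in L_S$.
\end{prop}

\begin{proof}
By (A), we may choose $q\in\{\ell,\ell+1\}$ with $q-1,q\in\wS$. For $l\in\bZ$
put
\[
\sigma_l=\Big\lceil\frac{l}{p+1}\Big\rceil-l,\qquad
v_l=(\sigma_l,\sigma_{l-q}).
\]
We have $\sigma_{l+1}=\sigma_l-1$ unless $p+1$ divides $l$, and in that case
$\sigma_{l+1}=\sigma_l\in p\bZ$. Hence $v_l\succ v_{l+1}$ and
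$v_l\le v_{l+1}+1$. The size of $v_l$ is $q-1$ or $q$. It depends only on $l$
modulo $p+1$, and both values occur.

Consider the string of $p^2$ consecutive cells beginning with $v_l$. Since
$p^2-1=(p-1)(p+1)$, we have $\sigma_{l+p^2-1}+p^2-1=\sigma_l+p-1$. So
\eqref{closing} holds whenever $v_l$ has size less than $p$. Choose $v_l$ of
size $\ell$, and let $\tau_\ell$ be the stable type of this string. Prefixing
the cells $v_l+jp^2,\dots,v_l+1$ does not affect \eqref{closing}. The first
assertions now follow from Lemma \ref{string} and Proposition \ref{realize}.

If $\ell+1\in S$, take $q=\ell+1$. The string of $p^2$ cells consists of its
first cell and $p-1$ full periods. We may give the first cell either size, and
the two resulting types differ by $[\ell]-[\ell+1]$.
\end{proof}

\section{Loops}
\label{loops}

The relations found so far do not cross gaps. To find some which do, we start
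from a system with $p$ blocks which is regular at $\infty$ and whose graph is a
single cycle. This cycle is the only obstacle to regularity at $0$. We shall
move it, one cell at a time, to a place where it can be removed.

\begin{defn}
A \emph{chain of period $n$} is a sequence of cells $(v_l)_{l\in\bZ}$,
considered up to a shift of the index, with $v_l\succ v_{l+1}$ and
$v_{l+n}=v_l-p$. A \emph{loop} is a chain of period $p$. Two loops are
\emph{adjacent} if one is obtained from the other by replacing one cell $v$ in
each period by a cell $\tilde v$ with $\tilde v\ge v$ or $\tilde v\le v$.
\end{defn}

A loop $Z$ defines a matrix system $Z(\eps)$ with cells $v_0,\dots,v_{p-1}$, in
which $Yf_l=f_{l+1}$ for $l<p-1$ and $Yf_{p-1}=\eps t^pf_0$. Shifting the index
amounts to a change of basis of kind (i). A \emph{$Z$-system} is a matrix
system which is regular at $\infty$, has $Z(\eps)$ as a principal submatrix,
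and has no oriented cycle in its graph other than that of $Z(\eps)$. Let
\[
\Gamma(Z)\subset\bZ^S/L_S
\]
be the set of classes of stable types of $Z$-systems. For $\ell\in S$, let
$F_\ell$ be the loop with cells $(-l,\ell-l)$, $l\in\bZ$.

\begin{lemma}
\label{flat}
We have $\Gamma(F_\ell)=\{p[\ell]\}$. If $Z$ has a cell of size $0$, then
$\Gamma(Z)\subset\{0\}$.
\end{lemma}

\begin{proof}
The system $F_\ell(\eps)$ is of the form $\cT^\eps$. So it is regular at
$\infty$, and $p[\ell]\in\Gamma(F_\ell)$.

Let $\cM$ be any $F_\ell$-system, and let $\cT^\eps$ come from
Proposition \ref{rays} with $j=1$. Its first $p$ cells form $F_\ell(\eps)$. The
remaining cells form a subsystem $\cK$, which is regular at $\infty$ by
Lemma \ref{string}. Join $\cM$ and $\cT^\eps$ along their common submatrix
$F_\ell(\eps)$. The resulting matrix system is an extension of $\cM$ by $\cK$,
so it is regular at $\infty$. No path in its graph leaves $\cT^\eps$ and
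returns to it. Its matrix is therefore also block triangular with one diagonal
block $\cT^\eps\cong\cT^0$ and all other diagonal blocks zero, so it is regular
at $0$. By Proposition \ref{realize},
$\tau(\cM)+\tau(\cT^\eps)-p[\ell]\in L_S$. As $\tau(\cT^\eps)\in L_S$, the
first assertion follows.

A cell of size $0$ can be deleted without changing a matrix system. If $Z$ has
such a cell, then this removes the only cycle of a $Z$-system. The system is
therefore regular at $0$ as well as at $\infty$.
\end{proof}

The change of basis in the next proof is a form of the elementary shift
equivalence of matrices used in symbolic dynamics.

\begin{lemma}
\label{move}
If $Z$ and $\widetilde Z$ are adjacent loops with no cell of size $p$, then
$\Gamma(Z)=\Gamma(\widetilde Z)$.
\end{lemma}

\begin{proof}
Let $\cM$ be a $Z$-system. Let $b$ be the index of the cell $v$ which is to be
replaced by $\tilde v$, and let $b^-\to b\to b^+$ be the neighboring arrows of
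the cycle.

There is a matrix system $\cT$, regular at $\infty$ and without oriented
cycles, which has an index $d$ with $v_d=\tilde v$. If $\tilde v$ has size $0$,
take this one cell with $Y=0$. Otherwise take the system $\cT^0$ of
Proposition \ref{rays} with $j=1$, and apply a change of basis of kind (i). In
both cases $\tau(\cT)\in L_S$.

We add one entry to the matrix of $\cM\oplus\cT$. If $\tilde v\ge v$, we add an
arrow $b^-\to d$ with the same entry as $b^-\to b$. Otherwise $\tilde v\le v$,
and we add an arrow $d\to b^+$ with the same entry as $b\to b^+$. Condition
\eqref{allowed} holds because $\widetilde Z$ is a loop. The new system is an
extension of one of $\cM,\cT$ by the other, so it is regular at $\infty$.

Let $\Sigma$ consist of $d$ and the indices of $Z(\eps)$. No path leaves
$\Sigma$ and returns to it. Thus the matrix is block triangular, with one
diagonal block indexed by $\Sigma$ and all other diagonal blocks zero. A change
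of basis within $\Sigma$ preserves this form.

In the first case, replace $f_d$ by $f_d+f_b$. The block indexed by $\Sigma$
becomes $\widetilde Z(\eps)$, with $d$ in place of $b$, together with the single
arrow $b\to b^+$. In the second case, replace $f_b$ by $f_b-f_d$. The block
becomes $\widetilde Z(\eps)$ together with the single arrow $b^-\to b$. Both
changes are of kind (ii), and both produce a $\widetilde Z$-system of stable
type $\tau(\cM)+\tau(\cT)$. Hence $\Gamma(Z)\subset\Gamma(\widetilde Z)$, and
the reverse inclusion follows by symmetry.
\end{proof}

It remains to connect loops by adjacencies. Choosing $p$ of the cells in each
period of a chain of period $n\ge p$ gives a loop, which we say is
\emph{contained} in the chain. Any two loops contained in one chain are
connected by adjacencies, since one $p$-element subset of $\bZ/n$ can be
carried to any other by moving elements to neighboring vacant places.

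Define the \emph{height function}
\[
h(i)=2\,\big|\wS\cap[0,i]\big|-i,\qquad 0\le i\le p .
\]
Thus $h(i)-h(i-1)$ is $1$ for $i\in\wS$ and $-1$ for a gap $i$.

Let $[\ell,\ell']$ be an interval which meets $S$ and has its ends in $\wS$. We
define a chain $C(\ell,\ell')$, one period of which is
\begin{multline*}
(0,\ell')\succ\dots\succ(0,\ell)\succ(-1,\ell-1)\succ\dots\succ(-\ell,0)\\
\succ\dots\succ(-\ell',0)\succ(-\ell'-1,-1)\succ\dots\succ(-p,\ell'-p).
\end{multline*}
Precisely, it consists of the translates by multiples of $p$ of the following
cells:
\begin{itemize}
\item $(0,i)$ and $(-i,0)$, for $i\in\wS\cap[\ell,\ell']$;
\item $(\sigma,\sigma+\ell)$, for $-\ell<\sigma<0$;
\item $(\sigma,\sigma+\ell')$, for $-p<\sigma<-\ell'$.
\end{itemize}
Its period is
\[
2\big(|\wS\cap[\ell,\ell']|-1\big)+\ell+(p-\ell')=p+h(\ell')-h(\ell).
\]
Note that $C(\ell,\ell)=F_\ell$.

\begin{lemma}
\label{widen}
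Enlarge $[\ell,\ell']$ by moving one of its ends to the next element of $\wS$.
Suppose that the chain of the larger interval has period greater than $p$. Then
both chains contain loops, and these are connected by adjacencies through loops
whose cells have sizes in the larger interval.
\end{lemma}

\begin{proof}
The map $(\sigma,\sigma')\mapsto(\sigma',\sigma+p)$ preserves $\succ$ and
$\ge$, and it changes the size $i$ into $p-i$. It carries $C(\ell,\ell')$ to
the chain $C(p-\ell',p-\ell)$ formed with the reflection of $S$. So we may
assume that the upper end moves, from $\ell'$ to $\ell''$.

For $-p-1\le j\le-\ell''$, define a chain $C_j$ as follows. In each period of
$C(\ell,\ell')$, remove the $p-\ell'$ cells $(\sigma,\sigma+\ell')$ with
$-p\le\sigma<-\ell'$. In their place insert the $p-\ell''+1$ cells
\[
(\sigma,\sigma+\ell'')\quad(j<\sigma\le-\ell''),\qquad
(\sigma,\sigma+\ell')\quad(-p\le\sigma\le j),
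\]
in decreasing order of $\sigma$. The period of $C_j$ is
$p+h(\ell'')-h(\ell)-1$, which is at least $p$.

The chain $C_{-\ell''}$ is a subchain of $C(\ell,\ell')$, and $C_{-p-1}$ is a
subchain of $C(\ell,\ell'')$. The chains $C_j$ and $C_{j-1}$ differ in one cell
of each period, where they have the comparable cells $(j,j+\ell')$ and
$(j,j+\ell'')$. They therefore contain adjacent loops.
\end{proof}

\begin{defn}
A \emph{rise} is a pair $\ell<\ell'$ in $\wS$ such that $h(\ell)<h(\ell')$ and
$h(\ell)<h(i)<h(\ell')$ for every $i\in S$ strictly between $\ell$ and $\ell'$.
Its \emph{height} is $h(\ell')-h(\ell)$.
\end{defn}

\begin{prop}
\label{relations}
\begin{enumerate}
\item Let $\ell\in\wS$. Suppose that $h(i)<h(\ell)$ for all $i\in\wS$ below
$\ell$, or that $h(i)>h(\ell)$ for all $i\in\wS$ above $\ell$. Then
$p[\ell]\in L_S$.
\item If $(\ell,\ell')$ is a rise, then $p[\ell]-p[\ell']\in L_S$.
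\end{enumerate}
\end{prop}

\begin{proof}
In (1) we may assume that $\ell\in S$. Under the first hypothesis,
Lemma \ref{widen} lets us enlarge $[\ell,\ell]$ step by step to $[0,\ell]$. The
chain $C(0,\ell)$ contains a loop with a cell of size $0$. So $p[\ell]\in L_S$
by Lemmas \ref{flat} and \ref{move}. The reflection $i\mapsto p-i$ interchanges
the two hypotheses and preserves realizability, which gives the other case.

If $\ell=0$ or $\ell'=p$, then (2) follows from (1). Otherwise both
$[\ell,\ell]$ and $[\ell',\ell']$ can be enlarged step by step to
$[\ell,\ell']$. Hence $\Gamma(F_\ell)=\Gamma(F_{\ell'})$, and Lemma \ref{flat}
applies.
\end{proof}

\section{The lattice of realizable types}
\label{conclusion}

We now show that the relations of Propositions \ref{rays} and \ref{relations}
leave no congruences other than (B) and (C). The pairing of minima and maxima
of $h$ in the proof is the one known as rainflow counting.

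\begin{thm}
\label{lattice}
If $S$ satisfies {\rm(A)}, then $L_S$ consists exactly of the elements of
$\bZ^S$ which satisfy {\rm(B)} and {\rm(C)}.
\end{thm}

\begin{proof}
Gaps and sparse intervals for $S$ remain such for every subset of $S$. So all
elements of $L_S$ satisfy (B) and (C), by Proposition \ref{AB} and
Theorem \ref{square}.

For the converse we first study a rise $(\ell,\ell')$. Let $m$ be the largest
element of $\wS$ below $\ell$, and $m'$ the smallest above $\ell'$, such that
\[
h(m)\notin[h(\ell),h(\ell')),\qquad h(m')\notin(h(\ell),h(\ell')] .
\]
If $m$ or $m'$ does not exist, then $p[\ell]$ and $p[\ell']$ lie in $L_S$ by
Proposition \ref{relations}. If $h(m)<h(\ell)$, then $(m,\ell')$ is a rise of
greater height. If $h(m')>h(\ell')$, then so is $(\ell,m')$. In the remaining
case we call the rise \emph{enclosed}, and we have
\[
h(m')\le h(\ell)\le h(i)\le h(\ell')\le h(m)\qquad
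\text{for all }i\in S\cap J,
\]
where $J=\{m+1,\dots,m'-1\}$. An enclosed rise has two properties.

First, $J$ is sparse. It suffices to test the initial subintervals which end,
and the terminal subintervals which begin, at some $i\in S$. In these, the
number of elements of $S$ minus the number of gaps is $h(i)-h(m)\le0$ and
$h(m')-h(i)\le0$ respectively.

Second, any rise $(r,r')$ with $r\in J$ and $r\ne\ell$ has smaller height than
$(\ell,\ell')$. Indeed, if $r<\ell$, then $h(r)\ge h(\ell)$. This forces
$r'<\ell$, and so $h(r')<h(\ell')$. If $r>\ell$, then
$h(r)>h(\ell)\ge h(m')$. This forces $r'<m'$, and so $h(r')\le h(\ell')$.

Now let $\ul a\in\bZ^S$ satisfy (B) and (C). By Proposition \ref{rays}, we may
modify $\ul a$ modulo $L_S$ so that each maximal run of consecutive elements of
$S$ contributes a single term. If the run contains $1$ or $p-1$, this term can
be removed, using the modules $k$ and $\Omega k$. Otherwise its coefficient is
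divisible by $p$, by (B).

By (A), every element of $S$ is an end of a rise. We pass to rises of greater
height as long as possible and apply Proposition \ref{relations}. Together with
$p^2\bZ^S\subset L_S$, this gives
\[
\ul a\equiv\sum_{\ell\in S_0}pc_\ell[\ell]\pmod{L_S},
\]
where no $c_\ell$ is divisible by $p$ and each $\ell\in S_0$ is the lower end
of a chosen enclosed rise. The right side satisfies (C), since $\ul a$ and the
elements of $L_S$ do.

Suppose that $S_0\ne\emptyset$, and take $\ell\in S_0$ whose rise has the least
height. Its sparse interval $J$ contains $\ell$ and no other element of $S_0$.
Condition (C) then gives $p\mid c_\ell$, a contradiction. Hence
$\ul a\in L_S$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Necessity was proved in \S\ref{bases} and \S\ref{cong}. For sufficiency we may
fix $S$ satisfying (A), as there are only finitely many choices.

The realizable types in $\bZ^S$ map onto a submonoid of the finite group
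$L_S/p^2\bZ^S$ which generates it, and hence onto the whole group. Choose a
realizable representative $\ul b$ of each class. Let
$\tau=\sum_{\ell\in S}\tau_\ell$, with $\tau_\ell$ as in
Proposition \ref{rays}. Choose $N$ larger than every coefficient of the
finitely many types $\tau+\ul b$.

If $\ul a$ satisfies (B) and (C), then $\ul a-\tau\in L_S$ by
Theorem \ref{lattice}. So for one of the representatives $\ul b$ there are
integers $j_\ell$ with
\[
\ul a=\ul b+\sum_{\ell\in S}\big(\tau_\ell+j_\ell\,p^2[\ell]\big).
\]
If all $a_\ell\ge N$, then all $j_\ell\ge0$. Every summand is then realizable,
and so is $\ul a$.
\end{proof}

\begin{remark}
Suppose that $\ul a$ is realizable and that $S$ has a gap. By
Proposition \ref{AB}(1), the number of blocks of size $p$ in a module of stable
type $\ul a$ is determined modulo $p$. Since $kE$ has type $p[p]$, all
sufficiently large numbers in this residue class occur.
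\end{remark}

\section{Questions}
\label{qc}

We close with three problems which Theorem \ref{main} leaves open. Our
constructions use many auxiliary blocks, and we have not tried to make $N$
small. Example \ref{one} shows that $N\ge2$.

\begin{ques}
What is the least possible value of $N$? Which types satisfying {\rm(A)},
{\rm(B)} and {\rm(C)} are not realizable?
\end{ques}

The matrix systems of \S\ref{constr} are special to rank two. In higher rank
one needs several commuting matrices, whose entries can no longer be chosen
independently.

\begin{ques}
For an elementary abelian $p$-group of rank $r\ge3$, which congruences define
the analogue of $L_S$? Do moduli higher than $p^2$ occur?
\end{ques}

Finally, Proposition \ref{realize} in general introduces blocks of size $p$.

\begin{ques}
Which realizable stable types are realized by a module with no block of
size $p$?
\end{ques}

\end{document}
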